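\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=false,linktocpage]{hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
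\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fro}{\mathfrak{o}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ol}{\overline}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bn}{\boldsymbol{\nu}}

\title[An equivariant integral form of Deligne's conjecture]{An Equivariant Integral Form of Deligne's Conjecture for Hecke Characters and their Artin Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kufner proved Deligne's conjecture for all critical algebraic Hecke characters. We prove an equivariant and integral refinement, over an arbitrary totally imaginary field and at all but finitely many ordinary primes: the normalized critical values of the twists by the characters of an abelian extension form a generator of the Fitting ideal of a Selmer module. Away from the centre, the result extends to twists by arbitrary Artin representations. For Hecke characters it also covers vanishing central values, and at non-anomalous primes it determines the corank and the elementary divisors of the Bloch--Kato Selmer group. The main new step deduces a formula for each character from a class number formula, by unique factorization of polynomials.
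\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Deligne's conjecture \cite{De79} says that a critical value of a motivic $L$-function is a period times an element of the coefficient field. For the motive $M(\chi)$ of a critical algebraic Hecke character with values in a number field $T$, it is a theorem of Kufner \cite{Kuf}:
\[
L(\chi,0)\in T\cdot c^+(\chi).
\]
This does not identify the factor in $T$, nor relate the factors belonging to different twists, and it gives no further information when $L(\chi,0)=0$. In this paper we treat these three questions at ordinary primes.

Let $\chi$ be a critical Hecke character of a totally imaginary field $L$, of conductor $\frf$. Its infinity-type is $\beta-\alpha$, where $\alpha\geq1$ is supported on a CM-type $\Phi$ lifted from a CM-subfield $K$, and $\beta\geq 0$ is supported on $\ol\Phi$. Fix $\iota:\ol\QQ\to\CC_p$. Let $\frp$ be the prime of $T$ induced by $\iota$ and let $\cO$ be the ring of integers of $T_\frp$. Let $P$ and $\ol P$ be the sets of places of $L$ induced by $\iota\Phi$ and $\iota\ol\Phi$. We call $\frp$ \emph{ordinary} if $P\cap\ol P=\emptyset$, that is, if $\iota$ maps the reflex field of $\Phi$ into $\QQ_p$. The reflex field lies in $T$, so the ordinary primes have density one among the primes of $T$. Put
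\[
\Omega(\chi)=\frac{\Omega^\alpha(\Omega^\vee)^\beta}{(\alpha-1)!\,(2\pi i)^{d(\beta)}},
\]
where $\Omega,\Omega^\vee$ are the periods of the abelian variety $\CC^\Phi/\cO_L$ and its dual, taken for bases of the differentials that are integral at $\iota$, as in \cite{KS}. The ratio $\Omega(\chi)/c^+(\chi)$ is algebraic by Blasius' period relation (cf.\ \cite{Kuf}). For almost all $p$ one may therefore read $c^+(\chi)$ for $\Omega(\chi)$ below.

Let $\rho$ be an Artin representation of $G_L$ over $T$, and let $N/L$ be a finite abelian extension with group $\Delta$. Let $V\supset\ol P$ be a finite set of finite places, disjoint from $P$, such that $\chi$, $\rho$ and $N$ are unramified outside $V\cup P$. With the local $\gamma$-factors of Tate and Deligne, set
\[
\cL_V(\chi\otimes\rho)=\prod_{v\in P}\gamma_v(\chi\otimes\rho)^{-1}\cdot L_{V\cup P}(\chi\otimes\rho,0).
\]
We define $\Theta\in\CC[\Delta]$ by
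\[
\eta(\Theta)=\Omega(\chi)^{-\dim\rho}\,\cL_V(\chi\eta\otimes\rho)\qquad\text{for all characters $\eta$ of $\Delta$.}
\]
Let $\TT$ be a Galois stable $\cO$-lattice in the $\frp$-adic realization of $M(\chi)\otimes\rho$. Let $Y$ be the second cohomology group of the Selmer complex of $\TT\otimes\cO[\Delta]$ with the zero condition at $V$ and no condition at $P$ (Section \ref{sec:alg}). Up to local $H^0$-terms at $P$, it is the Pontryagin dual of the Selmer group of $\TT^\vee(1)$ over $N$ with the opposite conditions. Write $d_L$ for the discriminant and $h_K^-$ for the relative class number. Our main result is the following.

\begin{thmA}
Assume that $\rho=1$, or that $L(\chi\circ N_{N'/L},0)\neq0$ for a finite Galois extension $N'\supset N$ of $L$ over which $\rho$ is trivial. (The latter is automatic unless $\chi$ has weight $-1$.)
\begin{enumerate}
\item Deligne's conjecture holds for $M(\chi)\otimes\rho$.
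\item If $\frp$ is ordinary and $p\nmid 6d_Lh_K^-$, then $\Theta$ lies in $\cO_{\CC_p}[\Delta]$ and
\[
\Theta\cdot\cO_{\CC_p}[\Delta]=\Fitt_{\cO[\Delta]}(Y)\cdot\cO_{\CC_p}[\Delta].
\]
\end{enumerate}
\end{thmA}

Part (1) follows formally from Kufner's theorem by Brauer induction, and the substance is in (2). It is the form that Kato's equivariant Tamagawa number conjecture \cite{Kato} takes in terms of Selmer complexes, and an analogue of the conjectures of Mazur and Tate \cite{MT}. There is no condition on the order of $\Delta$, on the image of $\rho$, or on the ramification of $\chi$, $\rho$ and $N$.

For $\rho=1$ no non-vanishing is assumed, and this leads to a result in arbitrary rank. Let $\ol\chi$ and $\ol\varepsilon$ be the reductions of the Galois character of $\chi$ and of the cyclotomic character. Call $\frp$ \emph{non-anomalous} if $p$ is prime to $\frf$, if $\ol\chi_v\neq1$ for $v\in\ol P$ and for $v\mid\frf$, if $\ol\chi_v\neq\ol\varepsilon_v$ for $v\in P$, and if $\ol\chi^2$ is not a power of $\ol\varepsilon$. Let $N/L$ be an abelian $p$-extension unramified at $p\frf$, and let $L(\chi,s,\sigma)$, for $\sigma\in\Delta$, be the partial $L$-functions. For homomorphisms $c_1,\dots,c_j:\Delta\to\ZZ/p^n$ form
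\begin{equation}\tag{1}\label{sums}
\sum_{\sigma\in\Delta}c_1(\sigma)\cdots c_j(\sigma)\,\frac{L(\chi,0,\sigma)}{\Omega(\chi)}\pmod{p^n}.
\end{equation}

\begin{thmB}
Let $\frp$ be ordinary and non-anomalous, with $p\nmid6d_Lh_K^-$. Let $X$ be the Pontryagin dual of the Bloch--Kato Selmer group $H^1_f(L,\TT\otimes\QQ_p/\ZZ_p)$ of $\chi$. Then the numbers $L(\chi,0,\sigma)/\Omega(\chi)$ are integral at $\iota$. For all $i\geq0$ and $n\geq1$, the sums \eqref{sums} with $j\leq i$ and varying $N$ generate the same ideal of $\cO_{\CC_p}/p^n$ as the Fitting ideal $\Fitt^i_\cO(X)$.
\end{thmB}

Thus the corank of the Selmer group is the least $j$ for which one of the sums is non-zero. The sums with this $j$ give the order of the Tate--Shafarevich group of \cite{BK}, and the later ones give its structure. The theorem applies for instance to CM abelian varieties of any rank, over any number field over which the complex multiplication is defined.

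For abelian extensions of imaginary quadratic fields, results of the type of Theorem A rest on elliptic units; see Rubin \cite{Ru}, Johnson-Leung--Kings \cite{JK} and Burungale--Flach \cite{BF}. For CM-fields, Hida--Tilouine \cite{HT} and Hida \cite{Hi} treated the anticyclotomic main conjecture. Hsieh \cite{Hs}, with a complement by Burungale--He--Tian--Ye \cite{BHTY}, proved one divisibility of the full main conjecture for certain characters of order prime to $p$. Hara--Ochiai \cite{HO} studied Artin twists over CM-fields assuming the main conjecture, following Greenberg's use of Brauer induction \cite{Gre}. For general totally imaginary fields, Kings--Sprang \cite{KS} proved integrality and constructed the $p$-adic $L$-function. The model for Theorem B is the work of Kurihara \cite{Kur} and Kim \cite{Kim} on elliptic curves over $\QQ$.

We do not prove the full equivariant Tamagawa number conjecture: non-ordinary primes, the primes dividing $6d_Lh_K^-$ and non-commutative group rings are not treated. We also do not remove the non-vanishing hypothesis for Artin twists at the centre.

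\subsection*{Outline of the argument}
\subsubsection*{Short summary}
Both theorems follow from an equivariant Iwasawa main conjecture for all finite extensions of $K$ (Theorem \ref{thm:MC}). It compares the measure $\theta^\an$ of Kings--Sprang with the determinant $\theta^\alg$ of a Selmer complex. No Euler system of units is known here. Instead we remove Euler factors at a set $Q$ of auxiliary primes, which produces trivial zeros. At a character $\psi$ of finite order, the leading terms of $\theta^\an$ and $\theta^\alg$ are then polynomials $D_Q^\an(\psi)$ and $D_Q^\alg(\psi)$ in $2|Q|$ variables.

\subsubsection*{Unique factorization}
For the trivial character of any field we compute both polynomials and find that they agree. This is a refined class number formula in the spirit of Gross \cite{Gro} and of Colmez' residue formula \cite{Col}. Over the field cut out by $\psi$ it says that
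\[
\prod_jD_Q^\an(\psi^j)=\mathrm{const}\cdot\prod_jD_Q^\alg(\psi^j).
\]
We choose $Q$ so that the factors on the right are irreducible and distinct. It follows that $D^\an_Q(\psi)$ is proportional to $D^\alg_Q(\psi^k)$, and the exponent $k\in\widehat\ZZ^\times$ turns out not to depend on $\psi$. The analytic polynomials are integral, and the algebraic ones have no common divisor. This gives the main conjecture twisted by $k$. Finally we show that $k=1$. Hsieh's theorem is used only in this last step.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} fixes the setting. Sections \ref{sec:alg} and \ref{sec:an} construct the algebraic and the analytic leading terms and prove the class number formula. The auxiliary primes are chosen in Section \ref{sec:aux}, and Section \ref{sec:ufd} contains the factorization argument. The main conjecture is proved in Section \ref{sec:MC}, and Theorems A and B in Section \ref{sec:final}.

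\subsection*{Notations}
We follow the conventions of \cite{Kuf}; in particular the Artin map is normalized geometrically. The $p$-adic Galois character attached to a Hecke character $\chi$ of infinity-type $\chi_a$ is $\widehat\chi(x)=\chi(x)\chi_a(x_p)^{-1}$, and $\varepsilon$ is the cyclotomic character. We regard Galois characters as idele characters. The local component at $v$ is $\chi_v$, and $\chi(v)$ is its value on a uniformizer if it is unramified. The $\gamma$-factors are taken at $s=0$, for the standard additive character $\mathbf e=\mathbf e_p\circ\mathrm{Tr}$ and the self-dual measure.

We write $\cO$ for the integers of a finite extension of $\QQ_p$, and $W\supset\cO$ for the integers of a finite extension of $\widehat{\QQ_p^{\mathrm{ur}}}$. Both are enlarged when necessary. Equality up to a unit is written $\sim$, and equality of polynomials up to a non-zero constant is written $\doteq$. The number of roots of unity in $L$ is $w_L$. A set of places also denotes the set of places above it in an extension.

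\section{Ordinary CM-types}\label{sec:prelim}
In Sections \ref{sec:prelim}--\ref{sec:MC}, the prime $p$ is odd, $K$ is a CM-field with an ordinary CM-type, and $L$ is any finite extension of $K$, with lifted type $\Phi$ and $[L:\QQ]=2g$. The ring $\cO_P=\prod_{v\in P}\cO_v$ has rank $g$ over $\ZZ_p$, and its norm $N_P$ satisfies $N_P(y)=y^\Phi$ for $y\in L$.

\subsection{Ray class groups}
A finite set $V$ of finite places is \emph{admissible} if $\ol P\subset V$ and $V\cap P=\emptyset$. Let $\cG_V$ be the Galois group of the maximal abelian extension of $L$ unramified outside $V\cup P$, and let $\bl:\cG_V\to\cO[[\cG_V]]^\times$ be the tautological character. We call $V$ \emph{large} if in addition its places topologically generate the ray class group modulo $P^\infty$. In that case the ring $\cO_{L,V}$ of $V$-integers is principal, its units are dense in $\cO_P^\times$, and
\[
\cG_V=(L_V^\times\times\cO_P^\times)/\ol{\cO_{L,V}^\times},\qquad L_V=\prod_{v\in V}L_v.
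\]

\begin{lemma}\label{lem:b}
There is a homomorphism $b:G_L\to\ZZ_p$, unramified outside $P$, with $b(v)\neq0$ for all $v\notin P$. The decomposition groups in $\cG_V$ of the places above $p$ have $\ZZ_p$-rank at least $2$.
\end{lemma}
\begin{proof}
If $y$ is a unit, then $y^\Phi$ is a root of unity. For $v\notin P$ write $v^h=(y)$ and put $b(v)=h^{-1}\log_p(y^\Phi)$. This defines a homomorphism on the ray class group modulo $P^\infty$, which we rescale to be integral. Since $|y^\Phi|^2=Nv^h$, we have $b(v)\ne0$. At a place above $p$, either $b$ or its analogue for $\ol\Phi$ is unramified and non-zero, whereas $\log_p\varepsilon$ is ramified.
\end{proof}

Let $L_b$ be the $\ZZ_p$-extension cut out by $b$. For sufficiently divisible $m$, its Galois group has characters attached to Hecke characters of infinity-type $-m\Phi$.

\subsection{The measure of Kings--Sprang}
We write the Gauss sums and Euler factors of \cite{KS} as $\gamma$-factors, which changes their measure by a constant and a group element.

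\begin{theorem}[\cite{KS}, Section 5]\label{thm:KS}
For admissible $V$ there is $\mu_V\in\cO_{\CC_p}[[\cG_V]][1/p]$ such that
\[
\mu_V(\widehat\chi)=\Omega_p(\chi)\,\cL_V(\chi)/\Omega(\chi)
\]
for all critical $\chi$ of CM-type $\Phi$ which are unramified outside $V\cup P$. The $p$-adic period $\Omega_p(\chi)\ne0$ depends only on the infinity-type, and it is a unit if $p\nmid d_L$.
\end{theorem}

The factors at $p$ that distinguish $\cL_V(\chi)$ from $L(\chi,0)$ never vanish. Indeed, $\chi(v)=1$ with $v\in\ol P$ would force $\beta=0$ at $v$ and weight $0$, contrary to $\alpha\geq1$. The case $v\in P$ is dual.

\section{Selmer complexes}\label{sec:alg}
In this section we define the algebraic $p$-adic $L$-function and its leading terms at trivial zeros. For Selmer complexes and their duality we refer to \cite{Ne}.

Let $(R,\mm)$ be a complete noetherian local ring with finite residue field of characteristic $p$; finite products of such rings are treated factor by factor. Let $V$ be admissible. For a finite free $R$-module $M$ with a continuous action of $G_L$, unramified outside $V\cup P$, put
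\[
C_V(M)=\Cone\Bigl(R\Gamma(G_{L,V\cup P},M)\to\bigoplus_{v\in V}R\Gamma(L_v,M)\Bigr)[-1].
\]
This is a perfect complex of Euler characteristic zero, compatible with base change. Its reduction modulo $\mm$ has no $H^0$ because $V\neq\emptyset$, and no $H^3$ because $P\ne\emptyset$. Hence it is represented by a square matrix $d:R^h\to R^h$ in degrees $1$ and $2$. We set
\[
Y_V(M)=\operatorname{coker}d,\qquad\theta^\alg_V(M)=\det d.
\]
Thus $\theta_V^\alg(M)$ generates the Fitting ideal of $Y_V(M)$. For characters we always obtain $d$ by specializing one fixed representative for $\bl$, and we write $\theta_V^\alg=\theta_V^\alg(\bl)$.

Let $\chi:\cG_V\to R^\times$, and let $Z\subsetneq V$ be a set of places with $\chi_v=1$. For $v\in Z$ the boundary maps give an element $e_v\in\ker d$, the image of $1\in H^0(L_v,R)$, and a map
\[
\partial_v:\Hom(L_v^\times,R)=H^1(L_v,R)\to Y_V(\chi).
\]
As $Z\neq V$, the $e_v$ are independent modulo $\mm$. Complete them to a basis by vectors $e'_j$. For $a=(a_v)_{v\in Z}$ define
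\[
D^\alg_{V,Z}(\chi;a)=\det\bigl((\partial_va_v)_{v\in Z},\,(de'_j)_j\bigr).
\]
This does not depend on the lifts of the $\partial_va_v$ to $R^h$. It is a multilinear form in $a$, well defined up to a unit and compatible with base change.

\begin{proposition}\label{prop:alg}
The following hold up to units that do not depend on $a$ and $c$.
\begin{enumerate}
\item Let $Z'\subset Z\subsetneq V$, $r=|Z\setminus Z'|$ and $X\in\mm$. Suppose $\chi_v=1$ for $v\in Z'$, and $\chi_v\equiv1+Xc_v\pmod{X^2}$ with $c_v\in\Hom(L_v^\times,R/X)$ for $v\in Z\setminus Z'$. Then
\[
D^\alg_{V,Z'}(\chi;a)\equiv X^rD^\alg_{V,Z}(\chi\bmod X;a,c)\pmod{X^{r+1}}.
\]
\item For $q\notin V\cup P$ one has $D^\alg_{V\cup q,Z}(\chi;a)=(1-\chi(q))D^\alg_{V,Z}(\chi;a)$. If $\chi(q)=1$, then $D^\alg_{V\cup q,Z\cup q}(\chi;a,\ord_q)=D^\alg_{V,Z}(\chi;a)$.
\item Let $\psi_i,\psi_j'$ be characters of finite order of finite extensions $L_i,L_j'$ of $L$. Suppose that
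\begin{equation}\label{relation}
\bigoplus_i\Ind_{L_i}^L\psi_i\cong\bigoplus_j\Ind_{L_j'}^L\psi'_j
\end{equation}
and that this representation is unramified outside $V\cup P$. Then $\prod_i\theta^\alg_V(\psi_i\bl)=\prod_j\theta_V^\alg(\psi_j'\bl)$, where each factor is formed over the field of its character.
\end{enumerate}
\end{proposition}
\begin{pro\end{proof}

\begin{proof}
(1) For $v\in Z\setminus Z'$, lift the vector $e_v$ belonging to $\chi\bmod X$ to $R^h$. Then $de_v\in XR^h$ represents its image under the Bockstein map. That map commutes with the boundary maps, and locally it sends $1$ to $\pm c_v\otimes X$. Hence $de_v\equiv\pm X\partial_vc_v$ modulo $X^2R^h+Xd(R^h)$. Now take determinants.

(2) If $\FF_q$ is the residue field of $q$, there is an exact triangle
\begin{equation}\label{triangle}
C_{V\cup q}(\chi)\to C_V(\chi)\to R\Gamma(\FF_q,\chi)=[R\xrightarrow{\,1-\chi(q)\,}R].
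\end{equation}
So $C_{V\cup q}(\chi)$ is represented by a block triangular matrix with diagonal blocks $d$ and $1-\chi(q)$. When $\chi(q)=1$, the new basis vectors in degrees $1$ and $2$ are $\pm e_q$ and $\pm\partial_q\ord_q$.

(3) By Shapiro's lemma, it suffices to see that $\theta_V^\alg(M\otimes\bl)$ does not depend on the lattice $M$ in a given representation. Let $\pi M\subset M'\subset M$, with $\pi$ a uniformizer. The cone of $C_V(M'\otimes\bl)\to C_V(M\otimes\bl)$ is represented by a square matrix over $\cO[[\cG_V]]/\pi$. Its determinant divisor over $\cO[[\cG_V]]$ is therefore trivial.
\end{proof}

\section{Eisenstein--Kronecker classes}\label{sec:an}
We now construct analytic forms with the same properties. We first make the class of \cite{KS} equivariant for the $V$-units. Then we pair it with the cocycles that Spiess \cite{Sp} and Dasgupta--Spiess \cite{DS} use for totally real fields.

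Let $V$ be large, $G=\cO_{L,V}^\times$, and let $\frc\notin V\cup P$ be a prime. Fix a complement to the roots of unity $\mu(L)$ in $L^\times$, and let $G_0$ be its intersection with $G$. It is free of rank $g-1+|V|$.

\subsection{The class $\kappa$}
For fractional ideals $\fra$ supported on $V$ let $A_\fra=\CC^\Phi/\fra$. We obtain these from $\CC^{\Phi|_K}/\cO_K$ by Serre's tensor construction, and we regard them via $\iota$ as abelian schemes over $W$. The algebraic differentials $\omega_\sigma=\Omega_\sigma dz_\sigma$ can be chosen so that $\Omega_\sigma$ depends only on $\sigma|_K$. The natural isogenies between the $A_\fra$ are \'etale, so they share one formal group $\widehat A$. It is a formal torus with torsion $L_P/\cO_P$.

Let $\delta$ generate the different of $\cO_P$. For $x\in\cO_P$ let $t^x$ be the character of $\widehat A$ given on torsion by $z\mapsto\mathbf e(xz/\delta)$. The ring of $\widehat A$ is then $B=W[[\cO_P]]$, the ring of measures on $\cO_P$. We have
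\[
d\log t^x=\sum_{\sigma\in\Phi}\sigma(x/\delta)\,\Omega_{p,\sigma}^{-1}\,\omega_\sigma.
\]
Here $\Omega_{p,\sigma}$ depends only on $\sigma|_K$, because $t^\delta$ is the pull-back of the corresponding character for $K$ along the trace. Choose a $\ZZ_p$-basis $x_1,\dots,x_g$ of $\cO_P$ and put $\omega=\bigwedge_id\log t^{x_i}$. The module of top forms is $\cM=B\omega$, and $u\in\cO_P^\times$ acts on it by push-forward: $u(t^x\omega)=N_P(u)^{-1}t^{x/u}\omega$.

Let $\cK$ be the inverse limit, along the surjective trace maps, of the global sections of the Cousin resolutions of $\Omega^g_{A_\fra/W}$. It is a complex of $G$-modules. By Serre duality, the trace along $y\in\cO_L$ acts on $H^i(A_\fra,\Omega^g)$ with eigenvalues that are products of $g-i$ of the numbers $\ol\sigma(y)$, $\sigma\in\Phi$. Since $\ol P\subset V$, the limit of these groups vanishes for $i<g$. So $\cK$ has cohomology only in degree $g$, where it is $W$.

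The cycle $f=N\frc\,[0]-A_\fra[\frc]$ defines a $G$-invariant cocycle in $\cK^g$, and it has degree zero. It is therefore the coboundary of a cochain $\tilde f$ of degree $g-1$ in the total complex of $C^\bullet(G,\cK)$, which is unique up to coboundaries.

The $V$-primary torsion sections of $A_\fra$ are indexed by $L_V/\fra_V$. Restriction to the completed local rings along these sections maps $\cK$ to a resolution of
\[
\Dist(L_V,\cM)=\Hom(C_c^\infty(L_V,\ZZ),\cM).
\]
The image of $f$ is supported at $0\in L_V$, where it is $(N\frc-1)[0]$. Thus $\tilde f$ defines a class
\[
\kappa\in H^{g-1}\bigl(G,\Dist(L_V\setminus0,\cM)\bigr).
\]
Let $e\in H^g(\cO_P^\times,\cM)$ be the class of the invariant cocycle $[0]$ in the Cousin resolution of $\cM$ on $\Spec B$, with $\cO_P^\times$ viewed as an abstract group. By construction, the boundary of $\kappa$ at $0\in L_V$ is
\begin{equation}\label{boundary}
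\pm(N\frc-1)\,e|_G.
\end{equation}

\subsection{The analytic forms}
Let $R$ be a local $W$-algebra of finite length and $\chi:\cG_V\to R^\times$ a continuous character. Let $u\in L_v^\times$ act on functions by $(u\varphi)(y)=\chi_v(u)^{-1}\varphi(y/u)$. Composing with the functional
\begin{equation}\label{functional}
\mu\omega\longmapsto\int_{\cO_P^\times}\chi(x)N_P(x)^{-1}\,d\mu(x)
\end{equation}
on $\cM$ gives a $G$-invariant pairing between $\Dist(L_V\setminus0,\cM)$ and $C_c^\infty(L_V\setminus0,R)$. We define cocycles on $L_v^\times$ by
\[
z_v(u)=(u-1)(\chi_v^{-1}1_{\cO_v})\in C_c^\infty(L_v^\times,R),\qquad z_{a_v}(u)=(u-1)(a_v1_{\cO_v})\in C_c^\infty(L_v,R).
\]
The second one is defined when $\chi_v=1$ and $a_v\in\Hom(L_v^\times,R)$; it extends to $0$ with value $-a_v(u)$. For $Z\subsetneq V$ as in Section \ref{sec:alg}, put
\[
D^\an_{V,Z}(\chi;a)=\pm\chi(\delta)^{-1}\frac{\det(\sigma x_i)}{[\cO_P:\delta\cO_P]^{1/2}}\Bigl\langle\kappa\cup\bigcup_{v\in Z}z_{a_v}\cup\bigcup_{v\in V\setminus Z}z_v,\ [G_0]\Bigr\rangle.
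\]
The factor in front is a unit, and the sign is fixed in the next proposition. By passing to limits, the definition extends to complete rings $R$.

\begin{proposition}\label{prop:interp}
Put $t_\frc(\chi)=N\frc-\chi(\frc)^{-1}$. For a suitable sign and all Hecke characters $\chi$ of infinity-type $-m\Phi$, with $m>\max(g,2)$ even, that are unramified outside $V\cup P$, one has
\[
D^\an_{V,\emptyset}(\widehat\chi)=w_L\,t_\frc(\chi)\,(m-1)!^g\,(\Omega_p/\Omega)^{m\Phi}\,\cL_V(\chi).
\]
\end{proposition}
\begin{proof}
Let $\nabla$ be the product of the invariant vector fields dual to the $\omega_\sigma$. Let $y\notin A_\fra[\frc]$ be a torsion point of order prime to $\frc$, and let $E\subset\cO_L^\times$ be a sufficiently small subgroup of finite index. We use Theorem 2.20 and Corollary 3.28 of \cite{KS} with $\beta=0$ (also recalled in \cite[Section 6]{Kuf}). They give a class $\mathrm{EK}\in H^{g-1}(A_\fra\setminus A_\fra[\frc],E;\Omega^g)$ on the generic fibre, with residue $f$, such that
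\[
\langle y^*\nabla^{m-1}\mathrm{EK},[E]\rangle=\pm\frac{(m-1)!^g}{\Omega^{m\Phi}}\sum_{\lambda\in(y+\frc^{-1}\fra)/E}\frac{f(\lambda-y)}{\lambda^{m\Phi}}\cdot\bigwedge_\sigma\omega_\sigma.
\]
The class defined by $\tilde f$ has the same residue, so the difference comes from $H^{g-1}(A_\fra,E;\Omega^g)$. Translations act trivially on $H^i(A_\fra,\Omega^g)$, so the spectral sequence shows that $\nabla^g$ kills this group. The formula therefore holds for $\tilde f$ too.

By Shapiro's lemma, $\bigcup_vz_v\cap[G_0]$ is the fundamental class of $G_0\cap\cO_L^\times$, with coefficient the restriction of $\chi_V^{-1}$ to a fundamental domain for $G_0/(G_0\cap\cO_L^\times)$ in $L_V^\times$. The integrand of \eqref{functional} is $\chi(x)N_P(x)^{m-1}$, and
\[
\chi(x)1_{\cO_P^\times}(x)=\sum_{z\in L_P/\cO_P}\varphi(z)t^x(z),\qquad\varphi(z)=\int_{\cO_P^\times}\chi(x)\mathbf e(-xz/\delta)\,dx,
\]
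where $\cO_P$ has volume $1$. Moreover $\nabla t^x=N_P(x/\delta)\Omega_p^{-\Phi}t^x$. So the pairing equals
\[
\pm\frac{(m-1)!^g}{\det(\sigma x_i)}\Bigl(\frac{N_P(\delta)\Omega_p^\Phi}{\Omega^\Phi}\Bigr)^m\sum_{\lambda}\chi_V(\lambda)^{-1}\lambda^{-m\Phi}\varphi(\lambda)f(\lambda).
\]
Here $\lambda\in L^\times/G_0$ is integral outside $V\cup P\cup\{\frc\}$, and $f$ is the function $N\frc\,1_{\cO_\frc}-1_{\frc^{-1}\cO_\frc}$ on $L_\frc$. As $\lambda^{-m\Phi}=\prod_v\chi_v(\lambda)$ and $\cO_{L,V}$ is principal, the sum is $w_L$ times a product of Tate integrals. The places outside $V\cup P$ give $t_\frc(\chi)L_{V\cup P}(\chi,0)$. By the local functional equation, the places in $P$ give $\chi(\delta)[\cO_P:\delta\cO_P]^{1/2}\prod_v\gamma_v(\chi)^{-1}$. Finally $\chi(\delta)N_P(\delta)^m=\widehat\chi(\delta)$.
\end{proof}

We define $\theta^\an_V=D^\an_{V,\emptyset}(\bl)/(w_Lt_\frc(\bl))$, for the moment in the total ring of fractions of $W[[\cG_V]]$. A measure is determined by its values on the characters of a single infinity-type. So the proposition has the following consequences.

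The element $\theta_V^\an$ is independent of $\frc$, and adding a place $q$ to $V$ multiplies it by $1-\bl(q)$. We use this to define it for all admissible $V$. It is a non-zero-divisor on every quotient of $\cG_V$ that surjects onto $\Gal(L_b/L)$, because the $L$-values for large $m$ do not vanish. Comparing with Theorem \ref{thm:KS}, we obtain
\begin{equation}\label{KS}
\theta_V^\an=C\cdot\mu_V,
\end{equation}
with a constant $C\neq0$ that is independent of $V$ and is a unit if $p\nmid d_L$.

\begin{proposition}\label{prop:an}
Parts (1) and (2) of Proposition \ref{prop:alg} hold for $D^\an$ up to sign. Part (3) holds for $\theta^\an$ up to a root of unity independent of $V$. Moreover, $D^\an_{V,Z}(\chi;a)\in w_LR$.
\end{proposition}
\begin{proof}
For $v\in Z\setminus Z'$, the cocycle $z_v$ is cohomologous in $C_c^\infty(L_v,R)$ to $u\mapsto(u-1)((\chi_v^{-1}-1)1_{\cO_v})$. The latter is $-Xz_{c_v}$ modulo $X^2$. As $Z\neq V$, all cup products remain supported in $L_V\setminus0$. This gives (1).

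For (2), the cocycles $z_q$ and $z_{\ord_q}$ take values in $C_c^\infty(L_q,R)^{\cO_q^\times}$, which is free over $R[L_q^\times/\cO_q^\times]$ with basis $1_{\cO_q}$. So its $H^1$ for the group $L_q^\times/\cO_q^\times$ is $R$. On a uniformizer $\pi$ the two cocycles are $-1_{\cO_q^\times}$ and $-1_{\pi\cO_q}$, with classes $\chi(q)-1$ and $-1$. By Shapiro's lemma we are left with the restriction of the class $\kappa$ for $V\cup q$ to $G_0$ and to functions $\varphi\otimes1_{\cO_q}$. By the uniqueness of $\tilde f$, this is the class $\kappa$ for $V$.

Part (3) follows from Proposition \ref{prop:interp}: $L$-functions are inductive, $\gamma$-factors are inductive up to Langlands' constants \cite{De73}, and the periods come from $K$.

Finally, $\mu(L)$ acts freely on $L_V\setminus0$, so both coefficient modules are acyclic for $\mu(L)$. The two classes being paired are defined on $G=G_0\times\mu(L)$, so on $G_0$ they are represented by cocycles with $\mu(L)$-invariant values. An invariant function is a norm, and its pairing with an invariant distribution is divisible by $w_L$.
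\end{proof}

There is a second kind of trivial zero, which comes from the places in $P$.

\begin{lemma}\label{lem:dual}
If $\chi_v=\varepsilon_v$ for all $v\in P$, then $D^\an_{V,Z}(\chi;a)=0$.
\end{lemma}
\begin{proof}
Now \eqref{functional} is $\mu(\cO_P^\times)$. Fix $v\in P$. For $\mathcal U=\cO_v$ or $v\cO_v$, let $I(\mathcal U)$ be the number obtained by using $\mu(\mathcal U\times\prod_{v'\neq v}\cO_{v'}^\times)$ instead. We must show that $I(\cO_v)=I(v\cO_v)$.

Let $u$ generate $v\cO_{L,V}$. Multiplication by $u$ defines isogenies between the $A_\fra$ with connected kernels. Their traces give an endomorphism of $\cK$ that commutes with $G$ and fixes $f$, so it fixes $\kappa$. On $\cM$ it sends $t^x\omega$ to $\varepsilon_P(u)^{-1}t^{x/u}\omega$ if $x\in u\cO_P$, and to $0$ otherwise. The element $u$ also fixes the classes of the local cocycles, since these are defined on abelian groups containing $u$. Hence $I(\cO_v)=(\chi_V\varepsilon_P)(u)^{-1}I(v\cO_v)$. The factor is $1$ because $u$ is a unit outside $V\cup P$.
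\end{proof}

\subsection{The trivial character}
Apply \eqref{functional} with $\chi=1$ to the class $e$, and evaluate on Pontryagin products. This gives an alternating form $e(u_1,\dots,u_g)$ on $\cO_P^\times$ with values in $W$. It factors through the pro-$p$ part $U$ of $\cO_P^\times$ and is $\ZZ_p$-multilinear.

\begin{lemma}\label{lem:euler}
If $u_1,\dots,u_g$ topologically generate a subgroup of finite index in $U$, then $e(u_1,\dots,u_g)$ is a unit times that index.
\end{lemma}
\begin{proof}
We may assume that the $u_i$ form a basis of $H=1+p\cO_P$, and we may work over $\ZZ_p$ instead of $W$. The class $e$ is defined on $\cO_P^\times$, so all cosets of $H$ contribute equally to \eqref{functional}. It remains to show that the functional $\phi(\mu\omega)=\mu(1+p\cO_P)\bmod p$ sends $e$ to a non-zero class in $H^g(H,\FF_p)$.

Let $x\in\cO_P$ act on $\cM$ by $t^x$. The continuous cohomology $H^i(\cO_P,\cM)=\Ext^i_B(\ZZ_p,\cM)$ is $\ZZ_p$ for $i=g$ and zero otherwise. So the continuous group $H^g(\cO_P\rtimes\cO_P^\times,\cM)$ is $\ZZ_p$, with a generator $\xi$. Both $\xi$ and $[0]$ define Yoneda extensions over the skew group ring $B\rtimes\cO_P^\times$. The lower $\Ext$ groups vanish, so these extensions are determined by their images in $\Ext^g_B(\ZZ_p,\cM)$, and both images are generators. Hence $e$ is, up to a unit, the restriction of $\xi$.

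The functional $\phi$ is invariant under the uniform pro-$p$ group $\mathcal B=p\cO_P\rtimes H$, whose cohomology with $\FF_p$-coefficients is the exterior algebra on $H^1$ by \cite{La}. Let $\alpha_1,\dots,\alpha_g\in H^1(\mathcal B,\FF_p)$ be the coordinates of $s\mapsto(s(1)-1)/p\in\cO_P/p$. Then $\alpha_i\cup\phi$ is the coboundary of the functional that integrates the $i$th coordinate of $(x-1)/p$ over $1+p\cO_P$. So $\alpha_i\cup\phi(\xi)=0$ for all $i$, and $\phi(\xi)$ is a multiple of $\alpha_1\cdots\alpha_g$. The multiple is non-zero, because $\phi(\xi)$ restricts to a generator on $p\cO_P$ by Shapiro's lemma. As the $\alpha_i$ restrict to a basis of $H^1(H,\FF_p)$, we are done.
\end{proof}

\begin{theorem}[Class number formula]\label{thm:CNF}
Let $Z=V\setminus\{v_0\}$ for some $v_0\in V$. Let $R$ be a quotient of $W$, and assume that the $a_v$ vanish on $\mu(L)$. Up to a unit independent of $a$,
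\[
D^\an_{V,Z}(1;a)=w_L(N\frc-1)\,D^\alg_{V,Z}(1;a).
\]
\end{theorem}
\begin{proof}
The map $G\otimes\ZZ_p\to U$ is surjective, and its kernel $\mathcal E$ is free with a basis $s_1,\dots,s_{|Z|}$. By Kummer theory, the Selmer complex of $\ZZ_p(1)$ dual to $C_V(\ZZ_p)$ has $H^1=\mathcal E$, and its $H^2\subset\ZZ_p^V$ is torsion-free. Hence $Y_V(\ZZ_p)=\Hom(\mathcal E,\ZZ_p)$ and $\partial_va_v=\pm a_v|_{\mathcal E}$. It follows that $D^\alg_{V,Z}(1;a)\sim\det(a_v(s_j))$.

On the analytic side put $z=\bigcup_{v\in Z}z_{a_v}$. The class $z_{v_0}\cup z$ is the boundary of $z$ for the closed subset $L_Z\times\{0\}$ of $L_V$. Its image in the cohomology of $C_c^\infty(L_V\setminus0,R)$ is therefore the boundary of $z(0)=\pm\bigcup_va_v$ for the closed subset $\{0\}$. By adjunction and \eqref{boundary}, the pairing is $\pm(N\frc-1)$ times the value of $e\wedge\bigwedge_va_v$ on a basis of $G_0$.

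To compute this value, lift the $a_v|_{G_0}$ to $W$. Choose $u_1,\dots,u_g\in G\otimes\ZZ_p$ generating a subgroup of finite index $I$ in $U$. By Lemma \ref{lem:euler}, the value on $(u_i,s_j)$ is $\sim I\det(a_v(s_j))$. These elements span a subgroup of index $I$ in $G\otimes\ZZ_p$, hence of index $\sim I/w_L$ modulo torsion. The formula follows.
\end{proof}

\section{Auxiliary primes}\label{sec:aux}
In this section we choose primes at which the algebraic forms are as non-degenerate as possible. The rank-lowering argument is Kolyvagin's, in the form given by Mazur--Rubin \cite{MR}. In order to obtain polynomials over a field, we pass to the limit with ultraprimes, as in \cite{Sw}.

\subsection{Ultraprimes}
Fix a non-principal ultrafilter $\mathfrak U$ on the natural numbers. Let $L_\infty/L$ be a Galois extension, ramified at finitely many places and containing $\mu_{p^\infty}$. An \emph{ultraprime split in $L_\infty$} is a sequence $q=(q_n)$ of primes, taken modulo $\mathfrak U$, such that in each finite subextension $q_n$ splits completely for $\mathfrak U$-almost all $n$. The module
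\[
H_q=\varprojlim_j\prod_{\mathfrak U}\Hom(L_{q_n}^\times,\ZZ/p^j)
\]
is free over $\ZZ_p$, with basis $\ord_q$ and a ramified element $\ell_q$.

Let $Q$ be a finite set of ultraprimes. Each construction with $V\cup Q_n$ and coefficients $R/\mm^j$ gives a construction with $V\cup Q$, by taking the ultraproduct over $n$ and then the limit over $j$. For fixed $j$ the Galois cohomology groups have bounded order, so the Euler characteristic formulas and Poitou--Tate duality survive. The algebraic forms still take values in $R$. For the analytic forms, $W$ is replaced by the complete discrete valuation ring $W^*=\varprojlim_j\prod_{\mathfrak U}W/p^j$, and $W[[\cG_V]]$ by $W^*[[\cG_V]]$. The identities of Sections \ref{sec:alg} and \ref{sec:an} pass to the limit.

Let $\fro$ be a complete discrete valuation ring with finite residue field of characteristic $p$, and let $\frk$ be its field of fractions. We consider characters $\chi:\cG_V\to\fro^\times$, trivial over $L_\infty$, of two kinds.
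\begin{itemize}
\item[(a)] $L_\infty/L$ is abelian and $\chi$ is \emph{regular}: $\chi_v\neq1$ for $v\in V$, and $\chi_v\neq\varepsilon_v$ for $v\in P$. Here $\frk$ may have characteristic $p$. We put $V_\chi=\emptyset$.
\item[(b)] $V$ is large, $\frk$ has characteristic zero, $\chi$ has finite order, and $L_\infty=NL_b(\mu_{p^\infty})$ with $N/L$ finite Galois. We put $V_\chi=\{v\in V:\chi_v=1\}$ if $\chi\neq1$, and $V_1=V\setminus\{v_0\}$. As $V$ is large, $V_\chi\neq V$.
\end{itemize}
In both cases, and on both sides, we define
\[
D_Q(\chi;a)=D_{V\cup Q,V_\chi\cup Q}\bigl(\chi;(\ord_v)_{v\in V_\chi},a\bigr).
\]
Writing $a_q=x_q\ell_q+y_q\ord_q$, we view $D_Q(\chi)$ as a polynomial that is linear in each pair $(x_q,y_q)$. By part (2) of Propositions \ref{prop:alg} and \ref{prop:an}, setting $a_q=\ord_q$ gives $D_{Q\setminus q}(\chi)$ up to a unit. For the same reason, in case (b) the polynomial is independent of $V$ up to $\doteq$.

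\subsection{Selmer groups}
Let $a_q\in H_q\otimes\frk$ be non-zero for all $q\in Q$. Let $\Sel(\chi,a)$ be the Selmer group of $\frk(\chi)$ with the following local conditions: none at $P$, zero at $V\setminus V_\chi$, the line $\frk a_q$ at $q\in Q$, and unramified everywhere else. Let $\Sel^*(\chi,a)$ be the dual Selmer group of $\frk(\varepsilon\chi^{-1})$.

Each class $s$ defines a homomorphism from $\cH=\prod_{\mathfrak U}G_{L_\infty}$ to $\frk$. Under conjugation by $G_L$, it is an eigenvector for the character to which $s$ belongs. Given finitely many classes and $\tau\in\cH$, Chebotarev's theorem provides a new ultraprime $q$, split in $L_\infty$, with $s(\Fr_q)=s(\tau)$ for all of them.

\begin{lemma}\label{lem:sel}\leavevmode
\begin{enumerate}
\item The groups $\Sel(\chi,a)$ and $\Sel^*(\chi,a)$ have the same dimension, and they vanish if and only if $D_Q^\alg(\chi;a)\neq0$. If the polynomial $D^\alg_Q(\chi)$ is non-zero, then $D^\alg_Q(\chi;a)\doteq\det(\langle a_q,s_j^*\rangle_q)$, where the $s_j^*$ form a basis of the dual Selmer group with no condition at $Q$.
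\item Non-zero classes in these groups give non-zero homomorphisms on $\cH$.
\item Suppose that $s(\Fr_q)s^*(\Fr_q)\neq0$ for some $s\in\Sel(\chi,a)$ and $s^*\in\Sel^*(\chi,a)$. Then adding $q$ to $Q$, with any ramified $a_q$, lowers the dimension by one.
\item Suppose that both groups vanish. Add two ultraprimes $q_1,q_2$, keeping $a$ fixed. The resulting form is a non-zero multiple of
\begin{equation}\label{two}
(y_1+Ax_1)(y_2+Bx_2)-Cx_1x_2,\qquad C=\epsilon\,s(\Fr_{q_2})\,s^*(\Fr_{q_2}).
\end{equation}
Here $s,s^*$ are non-zero classes, determined by $q_1$, that span the two Selmer groups with no condition at $q_1$. The constant $\epsilon\neq0$ does not depend on $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the Greenberg--Wiles formula, the places in $P$ contribute $g$ and the infinite places $-g$. For $\chi=1$ the place $v_0$ cancels the global $H^0$. All other terms are zero. By Poitou--Tate duality, $(Y_{V\cup Q}(\chi)/\langle\partial_v\ord_v:v\in V_\chi\rangle)\otimes\frk$ is dual to the span of the $s_j^*$, and $\partial_q$ is dual to localization at $q$. This gives the other assertions.

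(2) A class vanishing on $\cH$ is inflated from $\Gal(L_\infty/L)$. This group is abelian in case (a) and has open centre in case (b), so its $H^1$ with coefficients in a non-trivial character vanishes. If $\chi=1$, the class is a combination of $b$ and $\log_p\varepsilon$. It is unramified at $\ol P$ and zero at $v_0$, so it is zero by Lemma \ref{lem:b}.

(3) By reciprocity against $s$, every dual Selmer class with no condition at $q$ is unramified at $q$. So the new dual Selmer group is the kernel of evaluation at $\Fr_q$ on the old one.

(4) Let $s_i^*$ span the dual Selmer group with no condition at $q_i$, normalized by $\langle\ord_{q_i},s_i^*\rangle_{q_i}=1$. Let $s$ be the class with singular part $\ell_{q_1}$, and put $s^*=s_1^*$. By (1), the form is \eqref{two} with $C=\langle\ell_{q_1},s_2^*\rangle_{q_1}\langle\ell_{q_2},s_1^*\rangle_{q_2}$. The second factor is a fixed non-zero multiple of $s^*(\Fr_{q_2})$. The first is $\langle s,s_2^*\rangle_{q_1}=-\langle s,s_2^*\rangle_{q_2}=-s(\Fr_{q_2})$.
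\end{proof}

\begin{proposition}\label{prop:sep}
In case (a) there are $Q$ and $a\in\bigoplus_{q\in Q}H_q$ with $D_Q^\alg(\chi;a)\ne0$. In case (b), given finitely many distinct characters $\psi$, every $Q$ can be enlarged so that the polynomials $D_Q^\alg(\psi)$ are absolutely irreducible and pairwise non-proportional.
\end{proposition}
We then say that $Q$ \emph{separates} these characters.
\begin{proof}
A group is not the union of two proper subgroups. So parts (2) and (3) of the lemma allow us to lower the dimension of a Selmer group to zero. This proves the first assertion. It also lets us assume that all $D^\alg_Q(\psi)$ are non-zero. Non-vanishing and non-proportionality persist when $Q$ grows.

Let $\psi\neq\psi'$, and choose $a$ at which neither polynomial vanishes. Add any $q_1$. The four classes $s,s^*,s',s'^*$ of part (4) belong to distinct characters, so they are linearly independent on $\cH$. The image of $\cH$ in $\frk^4$ is thus a spanning subgroup, and it is Zariski dense. Hence we can choose $q_2$ with $C\neq C'$. As $C$ is determined by the form \eqref{two} up to scalars, the two polynomials are no longer proportional.

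For irreducibility we add one more ultraprime $q$. If $D^\alg_{Q\cup q}(\psi)$ is reducible, it has an irreducible factor $F$ not involving $a_q$, and $F$ divides $D^\alg_Q(\psi)$. The latter is multilinear, hence squarefree. For each $\psi$ and each of its irreducible factors $F$, choose a smooth point $a$ of the hypersurface $D_Q^\alg(\psi)=0$ with $F(a)=0$ and all components non-zero, enlarging $\frk$ if necessary. At such a point the matrix in part (1) has corank one, so the Selmer groups have dimension one. A group is not a finite union of subgroups of infinite index, so a single $q$ satisfies the hypothesis of part (3) at all these points. Then $D^\alg_{Q\cup q}(\psi;a,\ell_q)\neq0$, and $F$ does not divide $D^\alg_{Q\cup q}(\psi)$.
\end{proof}

\section{Unique factorization}\label{sec:ufd}
In this section all characters have finite order, and we compare the polynomials $D_Q^\an(\psi)$ and $D_Q^\alg(\psi)$. Suppose that $Q$ splits in an extension $L'/L$ and that $\psi$ is a character of $L'$. Then $D_Q(\psi)$ means the polynomial for the ultraprimes above $Q$, with the same $a_q$ at all ultraprimes above $q$.

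\begin{lemma}\label{lem:artin}
Assume a relation \eqref{relation} between representations of a finite Galois group $\Gal(N/L)$. Let $Q$ be split in $NL_b(\mu_{p^\infty})$. On both the analytic and the algebraic side,
\[
\prod_iD_Q(\psi_i)\doteq\prod_jD_Q(\psi_j').
\]
The choices of $\frc$ and $v_0$ in the factors are arbitrary. In particular, up to $\doteq$ the polynomials do not depend on them.
\end{lemma}
\begin{proof}
Take $V$ large for all the fields involved, and such that $N/L$ is unramified outside $V\cup P$. Choose a set $Q'$ of ultraprimes, split in $N(\mu_{p^\infty})$ and with $b(q')\neq0$, such that $H^1(G_{L,V\cup P\cup Q},\QQ_p(1))$ injects into its localizations at $Q'$. This is possible because $b$ and each non-zero class are non-zero homomorphisms over $N(\mu_{p^\infty})$. By Poitou--Tate duality, the restrictions $c_Q$ of the classes $c\in H^1(G_{L,V\cup P\cup Q\cup Q'},\ZZ_p)$ form a subgroup of finite index in $\bigoplus_{q\in Q}H_q$.

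Evaluate part (3) of Proposition \ref{prop:alg} or \ref{prop:an}, for the set $V\cup Q\cup Q'$, at the character $(1+X)^c$. By part (1), the factor belonging to $\psi$ is
\[
X^{|Z|}D_{V\cup Q\cup Q',Z}(\psi;c)+\text{higher terms},\qquad Z=V_\psi\cup Q\cup Q',
\]
up to a non-zero constant independent of $c$. If $\rho=\Ind\psi$, then
\[
|Z|=\sum_{v\in V\cup Q\cup Q'}\dim\rho^{G_v}-\dim\rho^{G_L},
\]
which is additive in $\rho$. So the products of the leading coefficients on the two sides are proportional.

Now replace $c$ by $c+tb$ with $t\in\ZZ_p$. The class $b$ is zero at $Q$, and it is a non-zero multiple of $\ord_v$ at each place above $V\cup Q'$. The leading coefficient belonging to $\psi$ is thus a polynomial in $t$ of degree at most $|Z|-|Q|\dim\rho$. Its coefficient in that degree is a non-zero constant times $D_Q(\psi;c_Q)$. Comparing these coefficients proves the identity at all $c_Q$, and these points are Zariski dense.
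\end{proof}

\begin{theorem}\label{thm:rigid}
There is $k=k_L\in\widehat\ZZ^\times$ such that
\[
D_Q^\an(\psi)\doteq D_Q^\alg(\psi^k)
\]
for every character $\psi$ of $L$ of finite order and every $Q$ split in $L(\psi)L_b(\mu_{p^\infty})$. If $L'/L$ is solvable, then $k_{L'}=k_L$.
\end{theorem}
\begin{proof}
Let $N=L(\psi)$ be the field cut out by $\psi$, and let $Q$ separate the powers of $\psi$. Lemma \ref{lem:artin} and Theorem \ref{thm:CNF} for $N$ give
\[
\prod_jD_Q^\an(\psi^j)\doteq D_Q^\an(1_N)\doteq D_Q^\alg(1_N)\doteq\prod_jD_Q^\alg(\psi^j).
\]
All factors have degree $|Q|$, and those on the right are absolutely irreducible and distinct. So the factors on the left are a permutation of those on the right. In particular $D^\an_Q(\psi)\doteq D_Q^\alg(\pi(\psi))$ for a unique power $\pi(\psi)$ of $\psi$.

Any two sets $Q$ lie in a separating one, and we may specialize $a_q$ to $\ord_q$. Therefore $\pi(\psi)$ does not depend on $Q$, and the relation holds for all $Q$. The map $\pi$ permutes each cyclic group of characters.

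Let $L'=L(\lambda)$ be cyclic over $L$. By what we have shown for $L'$, the corresponding map sends $\psi|_{L'}$ to $\psi^{k'}|_{L'}$ for some integer $k'$. Lemma \ref{lem:artin} gives
\[
\prod_jD_Q^\alg(\pi(\psi\lambda^j))\doteq D^\an_Q(\psi|_{L'})\doteq D^\alg_Q(\psi^{k'}|_{L'})\doteq\prod_jD_Q^\alg(\psi^{k'}\lambda^j).
\]
Taking $Q$ to separate the group $\langle\psi,\lambda\rangle$, we find
\begin{equation}\label{coset}
\pi(\psi\lambda^j)\in\psi^{k'}\langle\lambda\rangle\quad\text{for all }j.
\end{equation}
Hence $\pi(\psi)/\pi(\psi')\in\langle\psi/\psi'\rangle$ for all $\psi,\psi'$. If $\langle\psi\rangle\cap\langle\psi'\rangle=1$, this means that one exponent works for both characters. For any two characters there is a third, of order divisible by both orders, which is independent of each in this sense. So the exponents are compatible and define $k\in\widehat\ZZ$. It is a unit because $\pi$ is bijective.

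Finally, apply \eqref{coset} to characters $\psi$ of arbitrary order with $\langle\psi\rangle\cap\langle\lambda\rangle=1$. This gives $k_{L'}=k_L$ for cyclic extensions, and hence for solvable ones.
\end{proof}

\section{The equivariant main conjecture}\label{sec:MC}
The aim of this section is the following theorem. It imposes no condition on the ramification of $p$ in $L/K$.

\begin{theorem}\label{thm:MC}
Assume $p\nmid6d_Kh_K^-$. For every finite extension $L/K$ and every admissible $V$, one has $\theta_V^\an\sim\theta_V^\alg$ in $W[[\cG_V]]$.
\end{theorem}

\subsection{The main conjecture up to an exponent}
For $k\in\widehat\ZZ^\times$ let $[k]$ be the automorphism of $W[[\cG_V]]$ with $([k]\theta)(\chi)=\theta(\chi^k)$. Since $1-\bl(q)\sim1-\bl(q)^k$, a relation $\theta_V^\an\sim[k]\theta_V^\alg$ may be checked after enlarging $V$.

\begin{proposition}\label{prop:twisted}
With $k=k_L$, one has $\theta_V^\an\sim[k]\theta_V^\alg$. The component of $k$ in $\ZZ_p^\times$ is $1$.
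\end{proposition}
\begin{proof}
Let $V$ be large. Let $\cG=\Gal(L_\infty/L)$ be a quotient of $\cG_V$ with $L_\infty\supset L_b(\mu_{p^\infty})$. The characters of $\cG$ of finite order that are non-trivial at each $v\in V$ are Zariski dense, by Lemma \ref{lem:b}. Applying Theorem \ref{thm:rigid} to them, first with $Q=\emptyset$, we see that $[k]\theta_V^\alg$ is a non-zero-divisor. Put $u=\theta_V^\an/[k]\theta_V^\alg$. For $Q$ split in $L_\infty$ we then obtain
\begin{equation}\label{key}
D^\an_{V\cup Q,Q}(\bl;a)\sim w_L\,t_\frc(\bl)\,u\,D^\alg_{V\cup Q,Q}(\bl^k;a)
\end{equation}
over $\cG$. Indeed, the two forms are proportional at each of these characters, and the factor is found by setting $a_q=\ord_q$.

\emph{Step 1: $u$ is integral.} Take $\cG=\cG_V$. The ring $W^*[[\cG_V]]$ is Cohen--Macaulay and faithfully flat over $W[[\cG_V]]$ and $\cO[[\cG_V]]$. So it suffices to show that $u$ is integral at each of its primes of height one. Such a prime lies over a prime $\frh$ of $\cO[[\cG_V]]$ of height at most one.

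We may assume that $\bl^k\bmod\frh$ is regular and that $t_\frc(\bl)\notin\frh$. At the places above $p$, and for a suitable $\frc$, this follows from the rank statement in Lemma \ref{lem:b}. At the other $v\in V$ it is clear if $p\in\frh$, since $b(v)\neq0$. If $p\notin\frh$, we are on a single component of the generic fibre. We may then remove from $V\setminus\ol P$ the places where this component is unramified. By Chebotarev's theorem we can make $V$ large again using places at which $\bl\bmod\frh$ is non-trivial. This changes $u$ by a unit on the component.

These conditions say that a certain element does not lie in $\frh$. Choose a prime of dimension one containing $\frh$ and avoiding that element, and let $\fro$ be the normalization of the quotient by this prime. Proposition \ref{prop:sep}, applied to the resulting character, gives $Q$ and $a$ with $D^\alg_{V\cup Q,Q}(\bl^k;a)\notin\frh$. The left side of \eqref{key} is divisible by $w_L$, by Proposition \ref{prop:an}. So $u$ is integral at the given prime.

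\emph{Step 2: $u$ is a unit.} Take $L_\infty=L_b(\mu_{p^\infty})$, and choose $Q$ and $a$ with $D_Q^\alg(1;a)\neq0$. Evaluate \eqref{key} at $(1+X)^b$ and compare the coefficients of $X^{|V|-1}$, using part (1) of Propositions \ref{prop:alg} and \ref{prop:an}. This gives
\[
D_Q^\an(1;a)\sim w_L(N\frc-1)\,u(1)\,D_Q^\alg(1;a).
\]
By Theorem \ref{thm:CNF}, $u(1)$ is a unit. Now let $\psi$ be a character of $\cG_V$ of finite order and $N=L(\psi)$. We may assume $V$ large for $N$. As $k_N=k$, the induction formulas give $\prod_ju(\psi^j)\sim u_N(1)$, where $u_N$ is the analogue of $u$ for $N$. The right side is a unit and the factors on the left are integral. So all $u(\psi)$ are units, and therefore $u$ is a unit.

\emph{Step 3.} Choose a quadratic character $\psi\neq1$ that splits at $P$, enlarging $V$ if necessary, and choose $\frc$ with $\psi(\frc)=-1$. Put $\chi=\varepsilon\psi$, so that $t_\frc(\chi)\neq0$. If the $p$-component of $k$ is not $1$, then $\chi^k$ is regular. By Proposition \ref{prop:sep}, the right side of \eqref{key} is then non-zero at $\chi$ for some $Q$. This contradicts Lemma \ref{lem:dual}.
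\end{proof}

\subsection{The exponent}
To determine the rest of $k$, we need one known case.

\begin{theorem}[\cite{Hs}; \cite{BHTY}, Theorem 1.6]\label{thm:hsieh}
Let $K'\supset K$ be a CM-field with $p\nmid6d_{K'}h_{K'}^-$. Let $\psi$ be a character of $K'$ of order prime to $p$, which is unramified and non-trivial at each place above $p$. Let $\bn$ be the tautological character of the compositum of the cyclotomic and anticyclotomic $\ZZ_p$-extensions of $K'$. Then $\theta_V^\an(\psi\bn)$ divides $\theta_V^\alg(\psi\bn)$.
\end{theorem}

The cited result says that the Katz $p$-adic $L$-function of $\psi$ divides the characteristic power series of the $\psi$-part of the $P$-ramified Iwasawa module. Let us translate. We may take $V$ minimal. The Katz function is then $\sim\theta^\an_V(\psi\bn)$ by its interpolation property. As $\ol\psi_v\neq1$ for $v\in V$, inflation-restriction identifies the Iwasawa module with the dual of $H^1$ of the complex $C_V$ with discrete coefficients. This dual is the cokernel of the transpose of $d$, so its characteristic power series is $\theta_V^\alg(\psi\bn)$.

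\begin{proposition}\label{prop:k}
Assume $p\nmid6d_Kh_K^-$. Let $k\in\widehat\ZZ^\times$ have $p$-component $1$, and suppose that $\theta_V^\an\sim[k]\theta_V^\alg$ over $K$ for all $V$. Then $k=1$.
\end{proposition}
\begin{proof}
Otherwise $k\not\equiv1\pmod m$ for some $m$ prime to $p$. Let $F$ be the real subfield of $K$, and write $\psi^c$ for the conjugate of a character $\psi$ under $\Gal(K/F)$. By the Grunwald--Wang theorem there is $\psi$ of order $m$, unramified and non-trivial at each place above $p$, with $\langle\psi\rangle\cap\langle\psi^c\rangle=1$. Put $\psi_1=\psi$ and $\psi_2=\psi^k$. Let $V$ consist of $\ol P$ and the places ramified for $\psi$.

Call a prime $q$ of $F$ \emph{good} if it is inert in $K$, $Nq\equiv1\pmod p$ and $\psi(q\cO_K)=1$. For a finite set $Q$ of good primes put
\[
D_i(a)=D^\alg_{V\cup Q,Q}(\ol\psi_i;a),
\]
with coefficients in a large finite field $\FF$. The characters $\ol\psi_i$ are regular, so Lemma \ref{lem:sel} holds for these forms, with the same proof. Let $\gamma:G_K\to\ZZ_p$ be a surjection defining the cyclotomic $\ZZ_p$-extension.

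\emph{Step 1: choice of primes.} Let $\cH$ be the absolute Galois group of $K(\psi,\psi^c,\mu_{p^2})$. The character $\psi\psi^c$ has order $m$, and $K(\psi,\psi^c)$ is unramified at $p$. So there is $\tau\in G_F\setminus G_K$ with any prescribed value $\psi(\tau^2)\in\mu_m$ and any prescribed action on $\mu_{p^2}$. Consider a prime of $F$ with Frobenius $h\tau$, where $h\in\cH$. The value of a cocycle $s$ on its Frobenius over $K$ is
\[
s((h\tau)^2)=s(h)+s(\tau h\tau^{-1})+s(\tau^2).
\]
The characters $\ol\psi_i$ and $\ol\varepsilon\,\ol\psi_i^{-1}$, together with their conjugates, are eight distinct non-trivial characters. Choose at most one non-zero class for each of the first four. The resulting affine functions of $h$ have linearly independent linear parts, so a non-zero polynomial of degree less than $p$ in them is a non-zero function.

As $p\geq5$, we can thus lower the Selmer groups of $\ol\psi_1$ and $\ol\psi_2$ simultaneously, using good primes with $\gamma(q)\equiv0\pmod p$ and conditions $a_q=\ell_q+y\ord_q$, $y\in\FF_p$. A group that is already zero stays zero if we avoid one value of $y$. Once both are zero, we add good primes $q_1,q_2$ with $\gamma(q_1)\equiv0$ and $\gamma(q_2)\not\equiv0$. With $x_1=x_2=1$, formula \eqref{two} reads
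\[
D_i\doteq(y_1+A_i)(y_2+B_i)-C_i,
\]
and we choose $q_2$ so that $C_1\neq C_2$. Let $Q$ be the resulting set.

\emph{Step 2.} We claim that for all $a\in\bigoplus_{q\in Q}H^1(K_q,\FF_p)$ and all $t\in\FF$,
\begin{equation}\label{claim}
\prod_{j\in\FF_p^\times}D_1(ja+t\gamma)=0\iff\prod_{j\in\FF_p^\times}D_2(ja+t\gamma)=0.
\end{equation}
Note that $H^1(K_q,\FF_p)=H^1(F_q,\FF_p)$. Each non-zero class in $H^1(F,\mu_p)$ is non-zero on $\cH$. It is therefore non-trivial at some inert prime $q'$ with $Nq'\equiv1\pmod p$ and $\psi(q'\cO_K)\neq1$. By Poitou--Tate duality there are a finite set $Q'$ of such primes and a non-zero $c\in\Hom(G_F,\FF_p)$, unramified outside $Q\cup Q'$, which restricts to $a$. Let $\eta=\zeta_p^c$ and $K'=K(\eta)$.

The CM-field $K'$ is unramified at $p$, and $p\nmid h_{K'}^-$. Indeed, otherwise the coinvariants under $\Gal(K'/K)$ of the minus part of its class group would give an anticyclotomic extension of $K$ of degree $p$, unramified outside $Q\cup Q'$. This extension would be unramified everywhere, as $p\nmid Nq+1$ for $q\in Q\cup Q'$. That contradicts $p\nmid h_K^-$.

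Apply Theorem \ref{thm:hsieh} to $K'$, and specialize to the character $\bn$ of $K$. Put $V'=V\cup Q\cup Q'$. By the induction formulas and our hypothesis,
\[
\prod_{j\in\FF_p}\theta^\alg_{V'}(\psi^k\eta^j\bn)\quad\text{divides}\quad\prod_{j\in\FF_p}\theta^\alg_{V'}(\psi\eta^j\bn).
\]
The same holds with $\psi$ replaced by $\psi^k,\psi^{k^2},\dots$, so the two products agree up to a unit. The same argument for $K$ shows that the non-zero factors with $j=0$ agree, and we cancel them.

Put $\pi=\zeta_p-1$, lift $t$ to characteristic zero, and evaluate at $(1+t\pi)^\gamma$. By Proposition \ref{prop:alg}, the factor belonging to $\psi_i\eta^j$ becomes a unit times $\pi^{|Q|}(D_i(ja+t\gamma)+O(\pi))$. Comparing valuations gives \eqref{claim}.

\emph{Step 3.} For $y_1\in\FF_p\setminus\{-A_1,-A_2\}$ put $r_i=C_i/(y_1+A_i)-B_i$. Then \eqref{claim} says that
\[
\FF_p^\times(r_1-y_2)=\FF_p^\times(r_2-y_2)\quad\text{for all }y_2\in\FF_p.
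\]
This forces $r_1=r_2$: take $y_2=r_2$ if $r_2\in\FF_p$, and otherwise take $y_2=0$ and $y_2=1$. So two fractional linear functions of $y_1$ agree at $p-2\geq3$ points or more, and hence they coincide. In particular $C_1=C_2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MC}]
Let $N/K$ be a finite Galois extension containing $L$, and put $k=k_N$. Let $L'$ be an intermediate field. By Solomon's induction theorem, the trivial character of $\Gal(N/L')$ is an integral combination of characters $\Ind_{L_i}^{L'}1$ with $N/L_i$ solvable. We have $k_{L_i}=k$. So Proposition \ref{prop:twisted} and the induction formulas give $\theta_V^\an\sim[k]\theta_V^\alg$ over $L'$, for all $V$. The case $L'=K$ and Proposition \ref{prop:k} show that $k=1$. The case $L'=L$ is the theorem.
\end{proof}

\section{Critical values}\label{sec:final}
We return to the notation of the introduction and deduce the two main theorems.

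\subsection{Proof of Theorem A}
Let first $\rho=1$. Then (1) is Kufner's theorem. By Theorem \ref{thm:KS} and \eqref{KS}, $\Theta$ is a unit times the image of $\theta_V^\an$ under $\sigma\mapsto\widehat\chi(\sigma)\sigma|_N$. The image of $\theta_V^\alg$ generates $\Fitt(Y)$. So (2) follows from Theorem \ref{thm:MC}.

Now assume that $L(\chi\circ N_{N'/L},0)\neq0$. In weight different from $-1$ this holds by the non-vanishing of Hecke $L$-functions on and beyond the edge of convergence, together with the functional equation. For a cyclic subgroup of $\Gal(N'/L)$, this $L$-function factors into the entire $L$-functions of the twists of $\chi$ by the characters of the subgroup. So none of these vanishes at $0$. By Artin's induction theorem, $L(\chi\otimes\rho',0)$ is then finite and non-zero for every representation $\rho'$ of $\Gal(N'/L)$.

We may enlarge $T$, by \cite[Remarque 2.10]{De79}. Brauer's theorem in dimension zero \cite[Proposition 1.5]{De73} gives
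\[
\rho=(\dim\rho)\cdot1+\sum_in_i\Ind_{L_i}^L(\psi_i-1),
\]
with characters $\psi_i$ of $\Gal(N'/L_i)$. Both $L$-functions and the period $c^+$ are multiplicative in direct sums and invariant under restriction of scalars. So (1) follows from Kufner's theorem for $L$ and the $L_i$.

For (2) we may enlarge $V$ so that $N'/L$ is unramified outside $V\cup P$, and cancel the additional Euler factors in the Iwasawa algebra. By Theorem \ref{thm:MC} and the proof of Proposition \ref{prop:alg}(3), the element
\[
\theta_V^\an(\bl)^{\dim\rho}\prod_i\Bigl(\frac{\theta^\an_V(\psi_i\bl)}{\theta_V^\an(\bl|_{L_i})}\Bigr)^{n_i}
\]
is a unit of $W[[\cG_V]]$ times $\theta_V^\alg(M\otimes\bl)$, for any lattice $M$ in $\rho$. It remains to evaluate it at $\widehat\chi\eta$. On the component through this character, write each factor as a product of Euler factors and the function for the smallest admissible set. The Euler factors combine to those of $\rho$. The other functions are non-zero at $\widehat\chi\eta$, and their values are given by Theorem \ref{thm:KS} and \eqref{KS}. The periods and constants belonging to $L_i$ cancel in each quotient, and $\gamma$-factors are inductive in dimension zero \cite{De73}. The value is therefore $\eta(\Theta)$ times a unit independent of $\eta$. This proves (2). \qed

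\subsection{Proof of Theorem B}
Let $V_0$ consist of $\ol P$ and the primes dividing $\frf$. Since $\frp$ is non-anomalous, the Bloch--Kato condition on $\TT\otimes\QQ_p/\ZZ_p$ is zero at $V_0$ and everything at $P$, and the local $H^0$ vanish at $V_0$. So if $d$ represents $C_{V_0}(\TT)$, then $X$ is the cokernel of the transpose of $d$. We take $d=\operatorname{diag}(d_1,\dots,d_h)$ with all $d_j\in\frp\cO$.

Let $N/L$ be as in \eqref{sums}, and let $V$ consist of $V_0$ and the primes ramified in $N$. The element
\[
\Theta'=\Omega(\chi)^{-1}\sum_\sigma L(\chi,0,\sigma)\sigma
\]
differs from $\Theta$ by the factors $1-\chi(v)\Fr_v$ for $v\in\ol P$ and $1-(\chi(v)Nv\Fr_v)^{-1}$ for $v\in P$. For $v\in\ol P$, either $\chi(v)\in\frp\cO$, or $\widehat\chi$ is unramified at $v$ and $\chi(v)\not\equiv1$. The case $v\in P$ is dual. So these factors are units of the local ring $\cO[\Delta]$. By Theorem A, $\Theta'$ is a unit times the determinant of a matrix representing $C_V(\TT\otimes\cO[\Delta])$. In particular it is integral.

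Modulo $p^n$, the maps $\sigma\mapsto c_l(\sigma)\sigma$ are derivations of the group ring. The sum \eqref{sums} is obtained by applying $j$ of them to $\Theta'$ and then the augmentation. By the Leibniz rule it lies in the ideal generated by $\Fitt^j(Y_V(\TT))$. As $Y_V(\TT)$ surjects onto $Y_{V_0}(\TT)\cong X$, this proves one inclusion.

For the other we may assume that $i\leq h$ and that $\Fitt^i(X)\not\equiv0\pmod{p^n}$. Let $Q=\{q_1,\dots,q_i\}$ be a set of primes not dividing $p\frf$ with $Nq\equiv\chi(q)\equiv1\pmod{p^n}$. Let $\ell_q:L_q^\times\to\ZZ/p^n$ be surjective on units. By \eqref{triangle},
\[
D\coloneqq D^\alg_{V_0\cup Q,Q}\bigl(\widehat\chi\bmod p^n;(\ell_q)\bigr)\sim\det\begin{pmatrix}d&B^*\\B&*\end{pmatrix}.
\]
Modulo $\frp$, and up to non-zero factors depending only on $q$, the entries of $B$ and $B^*$ are $s_j(\Fr_q)$ and $s_j^*(\Fr_q)$. Here $s_1,\dots,s_h$ and $s_1^*,\dots,s_h^*$ are bases of the residual Selmer group and of its dual Selmer group. Expanding the determinant gives, up to a unit,
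\[
D\equiv\sum_{|J|=i}\det B_J\cdot\det B^*_J\cdot\prod_{j\notin J}d_j\pmod{\frp\Fitt^i(X)},
\]
where $J$ runs over subsets of $\{1,\dots,h\}$.

Divide by a generator of $\Fitt^i(X)$ and reduce modulo $\frp$. The result is a non-zero polynomial in the $s_j(\Fr_q)$ and $s_j^*(\Fr_q)$, of degree $2<p$ in the variables of each $q$. The characters $\ol\chi$ and $\ol\varepsilon\,\ol\chi^{-1}$ are distinct and non-trivial. So the $2h$ classes remain linearly independent over the field cut out by $\widehat\chi$ and $\varepsilon$ modulo $p^n$. By Chebotarev's theorem we can therefore choose $Q$ such that $D$ generates $\Fitt^i(X)$ modulo $p^n$.

It remains to realize $D$ as one of the sums. As $\ol\chi$ is not a power of $\ol\varepsilon$, every finite subgroup of $H^1(L,\mu_{p^n})$ injects into its localizations at finitely many primes $q'$ with $Nq'\equiv1\pmod{p^n}$ and $\ol\chi(q')\neq1$. By Poitou--Tate duality there are thus homomorphisms $c_1,\dots,c_i:G_L\to\ZZ/p^n$, ramified only at $Q$ and at such primes $q'$, such that $c_l$ restricts to $\ell_{q_l}$ at $q_l$ and to zero at the other primes of $Q$. Let $N$ be the field they cut out. Consider the character
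\[
\lambda=\prod_l(1+X_lc_l),\qquad X_l^2=0.
\]
The sum \eqref{sums} is the coefficient of $X_1\cdots X_i$ in $\lambda(\Theta')$. By Proposition \ref{prop:alg}(1), applied once for each $X_l$, and by part (2) for the primes $q'$, we have $\lambda(\Theta')\sim X_1\cdots X_i\,D$. This proves the other inclusion. \qed

\end{document}
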